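\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathsf B}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Relaxation limit beyond shock formation]{Global relaxation limit beyond shock formation for quasilinear balance laws and the Euler--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic relaxation; Euler--Poisson system; global classical solutions; large data; entropy solutions}
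\subjclass[2020]{35L60, 35L65, 35B25, 35Q35}

\begin{abstract}
For quasilinear hyperbolic systems with relaxation in several space dimensions, the existing theory justifies the equilibrium limit only while that limit is smooth. We justify it for all time, in every dimension, for linearly stable systems with one conserved quantity. We assume that the equilibrium characteristic speed varies by less than a fixed constant over the range of the data. The data may have arbitrarily large derivatives, and need neither decay nor lie near equilibrium. For every small relaxation time $\eps$, the solution is global and smooth, and it converges at the rate $\eps^{1/4}$ to the Kruzhkov entropy solution, which in general contains shocks. We also treat the Euler--Poisson system with arbitrary pressure and mobility, large data, and a self-consistent force of order $1/\eps$. The main tool is a pointwise gradient estimate which replaces the missing comparison principle and gives both the uniform bounds and all the entropy inequalities.
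\end{abstract}
\maketitle

\section{Introduction}

The charge carriers of a semiconductor or a weakly ionized plasma are accelerated by the electric field and slowed by collisions. When collisions are frequent, the two effects quickly balance, and the carriers move with a drift velocity fixed by the field and the local state \cite{MRS}. A hydrodynamic description is the one-fluid \emph{Euler--Poisson system}
\begin{equation}\label{EP}
\left\{
\begin{aligned}
&\pt\rho+\dive(\rho v)=0,\\
&\pt v+v\cdot\nabla v+\frac{\nabla p(\rho)}{\rho}=\frac1\eps\Big(E-\frac{v}{\mu(\rho)}\Big),\\
&E=E_0-\beta\nabla\phi,\qquad -\Delta\phi=\rho-1.
\end{aligned}\right.
\end{equation}
Here $\eps$ is the relaxation time, $p$ the pressure, $\mu$ the mobility, $E_0$ a constant applied field and $\beta>0$ the strength of the self-consistent field. The choice $\mu=1$, $E_0=0$, $\beta=\eps$ gives the usual damped system, which relaxes to a drift--diffusion equation on the time scale $1/\eps$. In the \emph{high-field regime}, $E_0$ and $\beta$ are fixed. The formal limit is then
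\begin{equation}\label{drift}
\pt\rho+\dive\big(g(\rho)E\big)=0,\qquad E=E_0-\beta\nabla(-\Delta)^{-1}(\rho-1),\qquad g(\rho):=\rho\mu(\rho).
\end{equation}
This equation has no diffusion, and shocks can form when $g$ is nonlinear.

System \eqref{EP} is an instance of the relaxation systems of Whitham and Liu \cite{Wh,Liu},
\begin{equation}\label{sys}
\pt U+\sum_{j=1}^dA_j(U)\partial_jU=\frac1\eps Q(U,E),\qquad U=(u,v)\in\mathcal O\subset\R\times\R^n,\quad Q=(0,q).
\end{equation}
The set $\mathcal O$ is open, the coefficients are smooth, $E$ is a parameter, and the first equation is a conservation law $\pt u+\dive F(U)=0$. We assume that $q$ vanishes on a smooth family of equilibria $\bar U(k,E)=(k,V(k,E))$. The formal limit of \eqref{sys} is
\begin{equation}\label{scl}
\pt u+\dive f(u,E)=0,\qquad f(k,E):=F(\bar U(k,E)).
\end{equation}
Two groups of earlier results bear on this limit.

\medskip\noindent
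\textbf{Well-posedness.} With a dissipative entropy and the Shizuta--Kawashima condition \cite{SK}, small localized perturbations of an equilibrium give global smooth solutions \cite{HN,Y2,XK}. Weak planar shock profiles of systems with scalar equilibrium are stable under such perturbations \cite{KZ}. For large data and small $\eps$, Peng \cite{Peng} constructed global smooth solutions of the damped isothermal Euler equations. Peng, Shou and Xu \cite{PSX}, whose work is our starting point, did so for the isothermal Euler--Poisson system in $\R^d$, $d\le5$. Choi and Jung \cite{CJ} treated the torus. These large-data proofs compare the solution with a smooth solution of the parabolic limit, and borrow the maximum principle of that limit.

\medskip\noindent
\textbf{Relaxation limit.} Convergence to a hyperbolic equilibrium holds very generally as long as the limit is smooth \cite{Y1,Tz}. After shocks appear, much less is known. In one dimension, Chen, Levermore and Liu \cite{CLL} treated $2\times2$ systems by compensated compactness, and uniform $BV$ bounds hold for particular models \cite{LNY,Bi}. In several dimensions, Katsoulakis and Tzavaras \cite{KT} and Natalini \cite{Na} proved convergence to the entropy solution for semilinear systems that preserve order and contract $L^1$. The Euler equations in several dimensions have neither property.

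\medskip\noindent
\textbf{Our contributions.} For quasilinear systems in dimension $d\ge2$, we know of no result which, for general data, gives existence uniformly in $\eps$ past the shock time of \eqref{scl}, or identifies the limit there. We obtain both from linear stability alone.

Fix a compact interval $I$ and a compact convex set $\mathcal E$ of parameters, possibly one point. For $(k,E)\in I\times\mathcal E$, write $\bar U=\bar U(k,E)$ and
\[
L(\xi)=Q_U(\bar U,E)-i\sum_j\xi_jA_j(\bar U).
\]
We assume the following, for all such $(k,E)$ and some $c>0$.
\begin{itemize}
\item[(H1)] There is a smooth symmetric $S(U)>0$ on $\mathcal O$ such that each $SA_j$ is symmetric.
\item[(H2)] The eigenvalues of $q_v(\bar U,E)$ have negative real parts. Those of $L(\xi)$ have real parts at most $-c\min\{1,|\xi|^2\}$, for all $\xi\in\R^d$.
\item[(H3)] $\langle S(\bar U)Q_U(\bar U,E)W,W\rangle<0$ for every real eigenvector $W$ of $\sum_j\xi_jA_j(\bar U)$, $\xi\ne0$.
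\end{itemize}

\begin{theorem}\label{T1}
Let $d\ge1$ and assume {\rm(H1)--(H3)}. There is $\delta_0>0$, depending only on the system, $I$ and $\mathcal E$, with the following property. Let $E\in\mathcal E$ be constant, and let $[u_1,u_2]$ lie in the interior of $I$ and satisfy
\begin{equation}\label{osc}
|\partial_uf(k,E)-\partial_uf(k',E)|\le\delta_0\qquad\text{for }k,k'\in[u_1,u_2].
\end{equation}
Let $U_0=(u_0,v_0)$ be smooth on $\R^d$ with bounded derivatives, and $u_1\le u_0\le u_2$. Suppose that $U_0$ takes values in a compact set $\mathcal U\subset\mathcal O$, and that the trajectory of $\dot U=Q(U,E)$ from each $(k,v)\in\mathcal U$ tends to $\bar U(k,E)$. Then there are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, system \eqref{sys} has a unique global smooth solution $U^\eps$ with data $U_0$, and
\begin{equation}\label{bounds}
u_1-\sqrt\eps\le u^\eps\le u_2+\sqrt\eps,\qquad |U^\eps|+\eps|\nabla U^\eps|\le C\qquad\text{on }\R_+\times\R^d.
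\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let $u^*$ be the Kruzhkov entropy solution of \eqref{scl} with data $u_0$. For every $T>0$ there is $C_T$, independent of $\eps$ and $x_0\in\R^d$, such that
\[
\sup_{0\le t\le T}\|(u^\eps-u^*)(t)\|_{L^1(B_1(x_0))}\le C_T\eps^{1/4},\qquad
\|v^\eps-V(u^\eps,E)\|_{L^2((0,T)\times B_1(x_0))}\le C_T\eps^{1/2}.
\]
\end{theorem}

\begin{remark}
We discuss the scope of the hypotheses.
\begin{itemize}
\item They cover the Shizuta--Kawashima class with one conserved quantity. There $SQ_U$ is symmetric and nonpositive of rank $n$ at equilibrium, and no eigenvector of $\sum\xi_jA_j$ lies in its kernel. So {\rm(H3)} is immediate, and {\rm(H2)} is proved in \cite{SK}. We do not need an entropy for \eqref{sys}, or any convexity of $f$.
\item Condition \eqref{osc} does not involve $\eps$ or the derivatives of the data. A restriction of this kind is to be expected, because the relaxation profile of a strong shock contains a discontinuity \cite{Wh}. We do not determine the best $\delta_0$.
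\item For fixed $\eps$, Lemmas \ref{slow} and \ref{max} show that each equilibrium $\bar U(k,E)$, with $k$ in the interior of $I$, is stable for all time under small smooth perturbations with no decay at infinity.
\end{itemize}
\end{remark}

The method also allows a self-consistent field.

\begin{theorem}\label{T3}
Let $d\ge1$, let $p$ and $\mu$ be smooth on $(0,\infty)$ with $p'>0$ and $\mu>0$, and let $0<\rho_1<1<\rho_2$. There is $\beta_0=\beta_0(d,p,\mu,\rho_1,\rho_2)\in(0,1]$ with the following property. Let $(\rho_0,v_0)$ be any smooth data on $\T^d$ such that $\rho_0$ has mean $1$ and $\rho_1\le\rho_0\le\rho_2$. Then there is $\eps_0>0$ such that, whenever
\[
0<\eps\le\eps_0,\qquad |E_0|\le\beta_0,\qquad 0<\beta\le\beta_0,
\]
system \eqref{EP} has a unique global smooth solution, and $\rho_1-\sqrt\eps\le\rho^\eps\le\rho_2+\sqrt\eps$.

For fixed $(E_0,\beta)$, every sequence $\eps\to0$ has a subsequence along which $(\rho^\eps,v^\eps)\to(\rho,\mu(\rho)E)$ in $L^1_{\rm loc}([0,\infty)\times\T^d)$. The limit is an entropy solution of \eqref{drift} with data $\rho_0$: for all $k>0$,
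\begin{equation}\label{entEP}
\pt|\rho-k|+\dive\big[\sgn(\rho-k)(g(\rho)-g(k))E\big]+\beta\sgn(\rho-k)g(k)(\rho-1)\le0.
\end{equation}
\end{theorem}

\begin{remark}
The existence statement is uniform from the scaling $\beta=\eps$ of \cite{PSX,CJ} up to forces larger by a factor of order $1/\eps$. The ratio $\rho_2/\rho_1$ and the velocity $v_0$ are arbitrary. We pass to a subsequence because we do not prove uniqueness for \eqref{drift}.
\end{remark}

Let us outline the argument. After rescaling to $\eps=1$, the solution varies slowly, and $u$ nearly solves a viscous conservation law. The errors in this approximation violate the maximum principle, and they act over times of order $1/\eps$ and longer. The difficulty is to show that their effect does not accumulate.

Over a long time $\tau$, the linearized flow is an average against a probability density, up to an error $e^{-c\tau}$ (Lemma \ref{kernel}). Fix a level $k$ which $u$ has not reached, and put $y=|u-k|$. For small $y$, we propagate a bound of the form
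\[
|\nabla u|\le\kappa\,(y-y^{3/2}).
\]
Because the right side is concave, averaging improves this bound by about $\kappa y^{3/2}$ at a point of equality. We choose $\tau$ proportional to $\log(1/y)$, so the time step depends on the point. The nonlinear terms and the error $e^{-c\tau}y$ are then both smaller than the gain, however small $y$ is. This prevents $u$ from reaching $k$.

If $u$ does cross the level $k$, we add to $y$ an envelope $\ell$ of the gradients at the crossing points (Proposition \ref{grad}). Entropy production of the wrong sign is then a small multiple of $\ell$. The dissipation at the crossings controls $\ell$, and the Kruzhkov inequalities follow (Proposition \ref{entropy}).

Several ingredients have known sources. The damping estimate uses compensating matrices as in \cite{SK,MZ}; see \cite{Ba} for nonlocalized estimates in one dimension. The kernel bounds use a saddle point argument of the kind familiar for difference schemes \cite{Th}. Lemma \ref{slow} follows the compactness method of \cite{AL}. The gradient estimate is modelled on Bernstein's method and on Hamilton's estimate for positive solutions of the heat equation \cite{Ha}. In a related direction, de Rijk \cite{dR} proved stability of one-dimensional reaction--diffusion wave trains under bounded perturbations, by means of the Cole--Hopf transform.

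Section \ref{S2} fixes the setting, and Section \ref{S3} studies the linearized system. Section \ref{S4} contains the local estimates. The gradient estimate and the bounds on $u$ are in Section \ref{S5}. The three theorems are proved in Sections \ref{S6}--\ref{S8}.

\section{Preliminaries}\label{S2}

Fix an integer $s>d/2+2$. Until further notice, $c$ and $C$ depend only on $s$, the system, $I$ and $\mathcal E$. Other dependences are shown by subscripts. We use three classical facts.
\begin{itemize}
\item Under (H1), smooth solutions exist locally, are unique and propagate at finite speed. They continue as long as $U$ stays in a compact subset of $\mathcal O$ and $\nabla U$ stays bounded \cite{Maj}. Local existence, uniqueness and continuation also hold for \eqref{EP} on $\T^d$, where $E$ is a lower-order term.
\item A bounded weak solution on $(-\infty,0)\times\R^d$ of $\pt w=\dive(\B\nabla w)$, with $\B$ bounded, measurable and uniformly elliptic, is constant. This follows by scaling from the De Giorgi--Nash H\"older estimate \cite[Ch.~III]{LSU}.
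\item For bounded Lipschitz data, the entropy solution of \eqref{scl} stays between the bounds of the data. On bounded time intervals, a space--time translation of size $\varrho$ changes it by $O(\varrho)$ in $L^1$ of any unit ball \cite{Kr}.
\end{itemize}

We pass to the fast variables $(t/\eps,x/\eps)$, again denoted by $z=(t,x)$, so that $\eps=1$. Through Section \ref{S5}, $U$ is a smooth, spatially periodic solution on $[0,t_1]\times\R^d$. We allow $E=E(t,x)\in\mathcal E$ to be a smooth periodic function. No constant depends on $t_1$ or on the period. Set
\[
r=v-V(u,E),\qquad G(t,x)=\|\nabla U(t)\|_{H^{s-1}(B_1(x))},\qquad \G=G+|r|.
\]
For small $\delta$ and a number $0\le\eta\le\delta$, we assume throughout
\begin{equation}\label{A}
u\in I,\qquad \G\le\delta,\qquad \|\nabla E(t)\|_{H^{s-1}(B_1(x))}+|\pt E|\le\eta.
\end{equation}
Then $|\nabla U|+|\nabla^2u|+|\pt u|\le CG$ and $|\pt U|\le C\G$. We say that \emph{the drift is at most $\delta'$} if there is an interval $I'\subset I$, containing the range of $u$, such that
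\[
|\partial_uf(k,E(z))|\le\delta'\qquad\text{for all }k\in I'\text{ and all }z.
\]
Finally, $[Z]_j$ denotes the supremum of $\|Z(t)\|_{H^j(B_1(x))}$ over the indicated set of points $(t,x)$.

\begin{lemma}
There is a smooth matrix $\B(u,E)$ such that, for $t'\le t$,
\begin{gather}
|r(t,x)|\le Ce^{-c(t-t')}|r(t',x)|+C\sup_{[t',t]}G(\cdot,x)+C\eta,\label{r}\\
F(U)-f(u,E)=-\B(u,E)\nabla u+\dive_{t,x}O(|r|)+O(\G^2+\eta).\label{CE}
\end{gather}
\end{lemma}

\begin{proof}
We have $\pt r=q_vr+O(|r|^2+G+\eta)$, with $q_v$ evaluated at $(\bar U(u,E),E)$. Let $H_v(u,E)>0$ solve $H_vq_v+q_v^{\top}H_v=-\mathrm{Id}$. Since $\pt H_v=O(\delta)$, differentiating $\langle H_vr,r\rangle$ gives \eqref{r}.

Next insert $v=V(u,E)+r$ in the equations for $v$, eliminate $\pt u$ by the first equation, and invert $q_v$. This writes $r$ as a linear combination of $\nabla u$ and $\nabla_{t,x}r$, with smooth coefficients depending on $(u,E)$, plus $O(\G^2+\eta)$. Now use $F(U)-f(u,E)=F_vr+O(|r|^2)$, and move the coefficients of $\nabla_{t,x}r$ inside the derivatives.
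\end{proof}

\section{Approximate positivity for the linearized system}\label{S3}

Fix $(k,E)\in I\times\mathcal E$. Let $\LL$ be the operator with symbol $L(\xi)$, and put $a=\partial_uf(k,E)$. All estimates are uniform in $(k,E)$.

By (H2), $0$ is a simple eigenvalue of $L(0)$, and the others have negative real parts. It continues to a holomorphic eigenvalue $\lambda(\xi)$, with projection $\Pi(\xi)$, for small $\xi\in\mathbb C^d$. On its eigenvector the linearized $r$ is $O(|\xi|)$. The linearization of \eqref{CE} therefore gives
\[
\Lambda(\xi):=\lambda(\xi)+ia\cdot\xi=-\B\xi\cdot\xi+O(|\xi|^3).
\]
By (H2), $\B\xi\cdot\xi\ge c|\xi|^2$ for real $\xi$. We fix a sufficiently small $\xi_0>0$.

\begin{lemma}\label{symm}
There are Hermitian matrices $H(\xi)$, measurable in $\xi$, with $c\le H\le C$, $|H(\xi)-S(\bar U)|\le C/(1+|\xi|)$ and
\[
\operatorname{Re}\langle H(\xi)L(\xi)W,W\rangle\le-c|W|^2+C\mathbf 1_{\{|\xi|\le\xi_0\}}|W_u|^2,
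\]
where $W_u$ is the first component of $W$.
\end{lemma}

\begin{proof}
For $|\xi|\le\xi_0$ take $H=\operatorname{diag}(1,H_v)$. On a bounded annulus $|\xi|>\xi_0$ take $H=\int_0^\infty e^{tL^*}e^{tL}dt$.

For large $\xi=|\xi|\omega$, put $A=\sum\omega_jA_j(\bar U)$ and try $H=S+iK/|\xi|$, with $K$ real and antisymmetric. Then
\[
HL+L^*H=SQ_U+Q_U^\top S+KA-A^\top K+O(|\xi|^{-1}).
\]
In an $S$-orthonormal eigenbasis of $A$, the matrix $KA-A^\top K$ can be any symmetric matrix whose diagonal blocks on the eigenspaces vanish. By (H3), we can thus make the leading term negative definite. The same $K$ works for nearby $(\omega,k,E)$, and compactness concludes.
\end{proof}

Let $\chi$ be a smooth even cutoff, equal to $1$ on $B_{\xi_0}$ and supported in $B_{2\xi_0}$. Lemma \ref{symm} and the spectral decomposition near $0$ give
\begin{equation}\label{semi}
e^{tL(\xi)}=\chi(\xi)e^{t\lambda(\xi)}\Pi(\xi)+O(e^{-ct}).
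\end{equation}
In particular $e^{t\LL}$ is uniformly bounded on every $H^j$. If $(\pt-\LL)Z=\mathcal N$ and $j>d/2$, a cutoff and finite propagation speed give
\begin{equation}\label{crude}
|Z(t,x)|\le C(1+t)^{d+1}\big([Z(0)]_j+[\mathcal N]_j\big),
\end{equation}
with suprema over points at distance at most $C(1+t)$ from $x$.

\begin{lemma}\label{kernel}
There are $c_1,C_0,\tau_0>0$ and, for $\tau\ge\tau_0$, probability densities $P_\tau$ supported in $\{|x|\le c_1\tau\}$, with the following properties.
\begin{itemize}
\item[(i)] $c\tau^{-d/2}e^{-C|x|^2/\tau}\le P_\tau(x)\le C\tau^{-d/2}e^{-c|x|^2/\tau}$ for $|x|\le c_1\tau$.
\item[(ii)] As $\tau\to\infty$, $\tau^{d/2}P_\tau(\sqrt\tau\,\cdot)$ converges locally uniformly to the heat kernel of $\dive(\B\nabla)$ at time $1$.
\item[(iii)] For $z=(t,x)$, put $\mathcal C_\tau(z)=[t-2\tau,t]\times B_{C_0\tau}(x)$ and
\[
\PP\psi=\int P_\tau(x')\,\psi(t-\tau,x-a\tau-x')\,dx'.
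\]
If $(\pt-\LL)W=\mathcal N$, then for $|\alpha|\le1$, with suprema over $\mathcal C_\tau(z)$,
\[
|\partial^\alpha W(z)-\PP\partial^\alpha W|\le C\tau^{d+1}\big(e^{-c\tau}[W]_{s-1}+[\mathcal N]_{s-1}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_\tau$ be the inverse Fourier transform of $\chi e^{\tau\Lambda}$. Since the system is real, $K_\tau$ is real, and so is $\Phi(\zeta)=\Lambda(i\zeta)$ for real $\zeta$. The function $\Phi$ is uniformly convex near $0$, and
\[
\Lambda(\xi+i\zeta)=\Phi(\zeta)-i\xi\cdot\nabla\Phi(\zeta)-\tfrac12\nabla^2\Phi(\zeta)\xi\cdot\xi+O(|\xi|^3).
\]
Hence $\operatorname{Re}\Lambda(\xi+i\zeta)\le\Phi(\zeta)-c|\xi|^2$. If $|\zeta|$ is small compared with $\xi_0$ and $x\cdot\zeta\ge0$, shifting the contour gives
\[
K_\tau(x)=(2\pi)^{-d}\int_{|\xi|\le\xi_0}e^{ix\cdot(\xi+i\zeta)+\tau\Lambda(\xi+i\zeta)}d\xi+O(e^{-c\tau}).
\]
For $|x|\le c_1\tau$, choose $\zeta$ with $\nabla\Phi(\zeta)=x/\tau$. Laplace's method yields
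\[
K_\tau(x)=\frac{e^{\tau\Phi(\zeta)-x\cdot\zeta}}{\sqrt{\det(2\pi\tau\nabla^2\Phi(\zeta))}}\big(1+O(\tau^{-1/2})\big)+O(e^{-c\tau}).
\]
Here $x\cdot\zeta-\tau\Phi(\zeta)$ is comparable to $|x|^2/\tau$. If $c_1$ is small, the last error is negligible against the main term. So $K_\tau$ satisfies (i) and (ii).

For $|x|>c_1\tau$, take for $\zeta$ a small fixed multiple of $x/|x|$. This gives $|K_\tau|\le Ce^{-c\tau}$. Integration by parts gives $|K_\tau|\le C(\tau/|x|)^{2d+2}$. The geometric mean of these bounds shows that $\int_{|x|>c_1\tau}|K_\tau|\le Ce^{-c\tau}$.

Let $P_\tau$ be the restriction of $K_\tau$ to $|x|\le c_1\tau$, normalized to have integral $1$. Then $\widehat P_\tau=\chi e^{\tau\Lambda}+O(e^{-c\tau})$, and by \eqref{semi}
\[
e^{2\tau L(\xi)}-e^{-i\tau a\cdot\xi}\widehat P_\tau(\xi)e^{\tau L(\xi)}=O(e^{-c\tau}).
\]
To prove (iii), cut off $W(t-2\tau)$ and $\mathcal N$ to $B_{C_0\tau}(x)$. For $C_0$ large, this changes $W$ neither near $z$ nor on the support of the average. The last display controls the homogeneous part of the solution. The Duhamel part is at most $C\tau^{1+d/2}[\mathcal N]_{s-1}$ in $H^{s-1}\subset C^1$.
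\end{proof}

\section{A priori estimates}\label{S4}

\subsection{Damping estimates}

\begin{lemma}\label{damp}
There is $R\ge2$ such that, for $\delta$ small, $t\ge R$ and $\mathcal Q=[t-R,t]\times B_{2R}(x)$,
\[
G(z)\le\tfrac14\sup_{\mathcal Q}G+C\sup_{\mathcal Q}|\nabla u|+C\eta.
\]
The same inequality holds with $\G$ in place of $G$.
\end{lemma}

\begin{proof}
Freeze $\bar E=E(z)$ and $\bar U=\bar U(u(z),\bar E)$. On $\mathcal Q$, $[U-\bar U]_s+[E-\bar E]_s\le CR\delta$. Let $\omega(x')$ be the product of $e^{-b\langle x'-x\rangle}$ and a cutoff which equals $1$ on $B_R(x)$ and is supported in $B_{3R/2}(x)$. Then $Z=\omega\nabla U$ solves
\begin{gather*}
\pt Z+\sum_jA_j(U)\partial_jZ=Q_U(\bar U,\bar E)Z+\mathcal N,\\
\|\mathcal N\|_{H^{s-1}}\le(Cb+C_R\delta)\|Z\|_{H^{s-1}}+C_b\big(e^{-bR/2}\sup_{\mathcal Q}G+\eta\big).
\end{gather*}
Consider the energy
\[
\mathfrak e=\sum_{|\alpha|\le s-1}\big\langle\big(S(U)+H(D)-S(\bar U)\big)\partial^\alpha Z,\partial^\alpha Z\big\rangle_{L^2},
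\]
which is comparable to $\|Z\|_{H^{s-1}}^2$. In its time derivative, freezing the coefficients costs at most $C_R\delta\,\mathfrak e$. For the term with $S(U)$, this follows from (H1), integration by parts and the usual commutator estimate. For the other terms, it holds because $H(D)-S(\bar U)$ maps $L^2$ to $H^1$. For $b$ small, Lemma \ref{symm} gives
\[
\mathfrak e'+c\,\mathfrak e\le C\|\omega\nabla u\|_{L^2}^2+C_b\big(e^{-bR/2}\sup_{\mathcal Q}G+\eta\big)^2.
\]
Fix $b$. For $t'\in[t-R/2,t]$ we obtain
\[
G(t',x)\le Ce^{-cR}\sup_{\mathcal Q}G+C\sup_{\mathcal Q}|\nabla u|+C\eta.
\]
Combine this with \eqref{r} on $[t-R/2,t]$. Then choose $R$ large, and finally $\delta$ small.
\end{proof}

\begin{lemma}\label{growth}
Let $b>0$ and $\delta\le\delta(b)$. With $G_*=\sup G(0,\cdot)+\eta$,
\[
G(t,x)\le C_be^{bt}G_*,\qquad |r(t,x)|\le Ce^{-ct}|r(0,x)|+C_be^{bt}G_*.
\]
\end{lemma}

\begin{proof}
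The standard local energy estimate gives $G\le Ce^{Ct}G_*$. Fix $T$. In the backward cone of a point with $t\le T$, the gradient $\nabla U$ solves the frozen linear system with a source of size $[\mathcal N]_{s-2}\le C_T\delta G_*+C\eta$. For $\delta$ small, \eqref{crude} gives $|\nabla u|\le C(1+T)^{d+1}G_*$ on $[0,T]$. By Lemma \ref{damp}, the same bound holds for $G+\eta$. Choose $T$ with $C(1+T)^{d+1}\le e^{bT}$, and iterate. The bound for $r$ follows from \eqref{r}.
\end{proof}

\subsection{A mean value formula}

\begin{lemma}\label{mean}
Let $k\in I$ and $\tau_0\le\tau\le t/2$. Form $\PP$ at $(k,E(z))$, and put $N=\sup_{\mathcal C_\tau(z)}(|u-k|+\G)$. If $\psi$ is $u$, $\nabla u$ or $r$, then
\[
|\psi(z)-\PP\psi|\le C\tau^{d+3}\big(e^{-c\tau}N+N^2+\eta\big).
\]
\end{lemma}

\begin{proof}
Put $W=U-\bar U(k,E(z))$. On $\mathcal C_\tau(z)$, we have $[W]_s\le C(N+\tau\eta)$ and $[(\pt-\LL)W]_{s-1}\le C(N^2+\tau^2\eta)$. Also $r$ equals a fixed linear function of $W$ up to $O(N^2+\tau^2\eta)$. Apply Lemma \ref{kernel}(iii).
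\end{proof}

\subsection{Persistence of slow variation}

\begin{lemma}\label{slow}
For each small $\delta$ there is $\delta'\in(0,\delta)$ with the following property. If \eqref{A} holds, the drift is at most $\delta'$, $\eta\le\delta'$ and $\G(0,\cdot)\le\delta'$, then $\G\le\delta/2$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Put $|z|_*=|x|+|t|^{1/2}$. Let $\Theta(t)$ be the supremum of $|u(z)-u(z')|/|z-z'|_*^{3/4}$ over points with times in $[0,t]$. It is continuous in $t$. Interpolating $\nabla u$ between $\nabla^2u$ and $\Theta$, and using Lemmas \ref{damp} and \ref{growth}, we get
\[
\sup_{[0,t]\times\R^d}\G\le C(\Theta(t)+\delta').
\]
Suppose that the lemma fails. Then for every small $\nu$ and every $\delta'\le\nu^4$ there is a solution for which $\Theta$ reaches $\nu$. By Lemma \ref{growth} and the boundedness of $I$, $\Theta(t)\to0$ as $\delta'\to0$, for fixed $t$. So we can choose $\delta'$ such that the first time $t_\nu$ with $\Theta=\nu$ exceeds $\nu^{-3}$. Up to that time $\G\le C\nu$.

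The supremum $\Theta(t_\nu)$ is attained at two points $z_\nu=(t_\nu,x_\nu)$ and $z_\nu'$. Put $\varrho=|z_\nu-z_\nu'|_*$ and $\omega=\nu\varrho^{3/4}$. Since $\omega\le|I|$, we have $\varrho\le C\nu^{-4/3}$, and hence $\varrho^2=o(t_\nu)$ as $\nu\to0$.

We claim that $\varrho\to\infty$. Apply Lemma \ref{mean} with $k=u(z)$ and fixed $\tau$, so that $N\le C\tau\nu$. In $\PP\nabla u$, replace $P_\tau$ by the heat kernel and integrate by parts. By Lemma \ref{kernel}(i)--(ii),
\[
|\nabla u(z)|\le\big(o_{\tau\to\infty}(1)+C\tau^{-1/8}\big)\nu+C_\tau\nu^2.
\]
Thus $\nabla u=o(\nu)$ uniformly on $[t_\nu/4,t_\nu]$. Iterating Lemma \ref{damp} gives $\G=o(\nu)$ on $[t_\nu/2,t_\nu]$. So $\nu\varrho^{3/4}\le o(\nu)(\varrho+\varrho^2)$, which proves the claim.

Let $k_\nu=u(z_\nu)$. The functions $\omega^{-1}\big(u(t_\nu+\varrho^2T,x_\nu+\varrho X)-k_\nu\big)$ are uniformly H\"older continuous. A subsequence converges locally uniformly on $\{T\le0\}$ to a nonconstant function $\tilde u$. We may assume $(k_\nu,E(z_\nu),\omega)\to(k,\bar E,\bar\omega)$. By \eqref{CE}, on bounded sets of $(T,X)$,
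\[
\pt u+\dive\Big[f(u,E)-f(k_\nu,E)-\B(u,E(z_\nu))\nabla u+\dive_{t,x}O(\nu)+O(\nu^2)\Big]=O(\nu^4).
\]
After rescaling, the drift and the three errors have sizes $\nu^4\varrho$, $\varrho^{-3/4}$, $\nu\varrho^{1/4}$ and $\nu^3\varrho^{5/4}$. All of them tend to $0$. Hence, in distributions,
\[
\partial_T\tilde u=\sum_{i,j}\partial_i\partial_j\Psi_{ij}(\tilde u),\qquad\Psi'(\cdot)=\B(k+\bar\omega\,\cdot\,,\bar E).
\]
If $\bar\omega=0$, this is a heat equation and $\tilde u$ grows sublinearly, so $\tilde u$ is constant.

If $\bar\omega>0$, then $\tilde u$ is bounded. Let $\tilde u_b$ be its spatial mollification at scale $b$. Since $\tilde u$ is $C^{3/4}$ in $X$, Taylor's formula for $\Psi$ gives $\partial_T\tilde u_b=\dive\big(\Psi'(\tilde u_b)\nabla\tilde u_b+O(b^{1/2})\big)$. The local energy estimate then gives $\nabla\tilde u\in L^2_{\rm loc}$. So $\tilde u$ is a bounded weak solution of a uniformly parabolic equation, and is again constant. This is a contradiction.
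\end{proof}

\section{Gradient estimate and upper and lower bounds for $u$}\label{S5}

In this section, \eqref{A} holds and the drift is at most $\delta$. Fix $G_0\in(0,\delta]$ with $\G(0,\cdot)\le G_0$. We use two small parameters $\gamma,\kappa\in(0,1)$, on which $c$ and $C$ do not depend. \emph{The number $\delta$ is always sufficiently small in terms of $\gamma$ and $\kappa$}; in particular $\delta\le e^{-1/\kappa^2}$.

Put $\|z\|=\kappa|x|+\kappa^2|t|$. For a level $k\in I'$, define
\begin{gather*}
w=u-k,\qquad J=F(U)-f(k,E),\qquad \ell_0(t)=G_0^{3/4}e^{-\gamma\kappa^2t}+\eta^{3/5},\\
\ell_1(z)=\kappa^{-1}\sup\big\{|\nabla u(z')|e^{-\gamma\|z-z'\|}:\ z'\in[0,t_1]\times\R^d,\ u(z')=k\big\},\\
\ell=\ell_0+\ell_1,\qquad y=|w|+\ell,
\end{gather*}
with $\sup\emptyset=0$. Then $\log\ell$ is $\gamma$-Lipschitz for $\|\cdot\|$, $\ell\le C\delta^{3/5}/\kappa$ and $\eta\le\ell^{5/3}$. Moreover
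\begin{equation}\label{cons}
\pt w+\dive J=-\dive f(k,E)=O(\eta),\qquad J=F_vr+O(\delta|w|+|r|^2).
\end{equation}
Lemma \ref{growth} with $b=\gamma\kappa^2$ gives
\begin{equation}\label{gr}
\G\le C_{\gamma,\kappa}e^{\gamma\kappa^2t}(G_0+\eta)\le\delta^{1/5}e^{2\kappa^2t}\ell_0(t).
\end{equation}
Consequently,
\begin{equation}\label{late}
|\nabla u(z)|\ge\kappa^2y(z)\quad\Longrightarrow\quad\kappa^2t\ge\frac12\log\frac{y(z)}{\ell(z)}+\frac2\kappa.
\end{equation}
Let $h(y)=y/(1+\sqrt y)$. It is concave, $0<h'\le1$, and $-h''(y)\ge cy^{-1/2}$ for $y\le1$.

\begin{proposition}[Gradient estimate]\label{grad}
There is $\gamma>0$ such that, for all sufficiently small $\kappa$ and all $k\in I'$,
\begin{equation}\label{key}
|\nabla u|\le\kappa\big(h(y)+\sqrt{\ell y}\,\big)\qquad\text{on }[0,t_1]\times\R^d.
\end{equation}
\end{proposition}

We first derive two consequences of \eqref{key}, for use in a continuity argument.

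\begin{lemma}\label{comp}
If $\kappa$ is small and \eqref{key} holds up to some time, then up to that time
\[
\G+|J|\le C\kappa y,\qquad y(z')\le e^{C\kappa|z-z'|}y(z),\qquad y(z')\le Ce^{C\|z-z'\|}y(z).
\]
\end{lemma}

\begin{proof}
By \eqref{key}, $|\nabla u|\le2\kappa y$. Let $C_1\ge2$, and suppose that $\G\le C_1\kappa y$ up to a time $t\ge R$. By \eqref{gr}, this holds strictly up to time $R$. Then $|\nabla_{t,x}\log y|\le CC_1\kappa$. For $\kappa$ small, $y$ thus varies by a factor at most $2$ on the cylinder of Lemma \ref{damp}. That lemma gives $\G\le(C_1/2+C)\kappa y$. With $C_1$ large, continuity and \eqref{cons} prove the first two inequalities.

Consider a cylinder of radius $b/\kappa$ and duration at most $b^2/\kappa^2$, and let $\bar y$ be the maximum of $y$ on it. At each time, $w$ oscillates by at most $4b\bar y$. By \eqref{cons}, its spatial mean changes by at most $Cb\bar y$. The oscillation of $\ell$ is also at most $Cb\bar y$. For a small fixed $b$, it follows that $y\ge\bar y/2$ on the cylinder. A chain of such cylinders gives the last inequality.
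\end{proof}

\begin{lemma}\label{blow}
Take a sequence of solutions, levels and parameters with $\kappa\to0$. Let $z_n$ be points such that \eqref{key} holds up to time $t_n$, $\kappa^2t_n\to\infty$ and $y(z_n)\le A\ell(z_n)$, with $A$ fixed. Put $\ell_*=\ell(z_n)$ and
\[
(\tilde w_n,\tilde J_n)(T,X)=\Big(\frac w{\ell_*},\frac J{\kappa\ell_*}\Big)\Big(t_n+\frac T{\kappa^2},x_n+\frac X\kappa\Big).
\]
Along a subsequence, $(\tilde w_n,\nabla\tilde w_n,\tilde J_n)\to(\tilde w,\nabla\tilde w,-\B\nabla\tilde w)$ locally uniformly on $\{T\le0\}$. Here $\B=\lim\B(k,E(z_n))$, and $\tilde w$ is a smooth solution of $\partial_T\tilde w=\dive(\B\nabla\tilde w)$ with $|\tilde w|\le CAe^{C(|X|+|T|)}$.
\end{lemma}

\begin{proof}
Let $\tilde r_n$ be the rescaling of $r/(\kappa\ell_*)$. By Lemma \ref{comp}, the functions $\tilde w_n$, $\nabla\tilde w_n$ and $\tilde r_n$ are bounded by $CAe^{C(|X|+|T|)}$. Fix $M>1$, and extract a subsequence along which they converge locally weakly-$*$ at time $-M$.

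For $1-M\le T\le0$ and $|X|\le M$, apply Lemma \ref{mean} with $\tau=(T+M)/\kappa^2$. We have $N\le CA\ell_*e^{CM/\kappa}$, so the error is $o(\kappa\ell_*)$. The rescaled shift $\kappa a\tau$ tends to $0$. By Lemma \ref{kernel}(i)--(ii), the three functions converge uniformly on this set to the heat evolutions of their weak limits. Now take a diagonal subsequence in $M$.

By \eqref{cons}, $\tilde J_n$ converges locally uniformly as well. After division by $\kappa\ell_*$ and rescaling, the errors in \eqref{CE} tend to $0$ in distributions. So the limit of $\tilde J_n$ is $-\B\nabla\tilde w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{grad}]
By \eqref{late}, the inequality is strict at $t=0$. Suppose that equality first occurs at $z=(t,x)$. Put $Y=y(z)$ and $\ell_*=\ell(z)$. Since $c\kappa Y\le|\nabla u(z)|\le C\delta$, we have $Y\le C\delta/\kappa$, and \eqref{late} applies. Replacing $w$ by $-w$ if necessary, assume $w(z)\ge0$. Let $e=\nabla w(z)/|\nabla w(z)|$.

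We use constants $b$, $T_1$, $\sigma_0$, chosen in this order and independent of all sufficiently small $\gamma$ and $\kappa$.

\medskip\noindent
$\bullet$ \emph{Case 1: $\ell_*\le\sigma_0^2Y$.} Set
\[
\sigma=\sqrt Y+\sqrt{\ell_*/Y}\le2\sigma_0,\qquad T=T_1+\kappa^{3/2}\log(1/\sigma),\qquad\tau=T/\kappa^2.
\]
By \eqref{late}, $2\tau\le t$. If $\sigma_0$ and $\kappa$ are small, each factor $Ce^{CT}$ below is at most $\sigma^{-1/10}$.

\smallskip
\emph{Step 1: The error in the mean value formula.} Lemma \ref{comp} gives $N\le CYe^{C\kappa\tau}$. For small $\kappa$,
\[
C\tau^{d+3}e^{-c\tau}N\le e^{-c\tau/2}Y\le\kappa\sigma^2Y.
\]
Since $\eta\le Y^{5/3}$ and $Y\le\sigma^2$, we also have
\[
C\tau^{d+3}(N^2+\eta)\le C_\kappa\sigma^{-1/20}Y^{5/3}\le C_\kappa Y^{1/24}\sigma^{6/5}Y.
\]
As $\delta$ is small in terms of $\kappa$, Lemma \ref{mean} gives
\begin{equation}\label{mv}
|w(z)-\PP w|+|\partial_ew(z)-\PP\partial_ew|\le C\kappa\sigma^{6/5}Y.
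\end{equation}

\emph{Step 2: Concavity.} Write the points in the average as $z'=(t-\tau,x-a\tau+X/\kappa)$, and regard $w,\ell,y$ as functions of $X$. Then $\|z-z'\|\le|X|+2T$. The density of $\PP$ in $X$ is at most $CT^{-d/2}e^{-c|X|^2/T}$. For $|X|\le T$ it is at least $cT^{-d/2}e^{-C|X|^2/T}$.

If $w(z')\le0$, then $w$ vanishes on the segment from $z$ to $z'$, and $y=\ell$ at that zero. So Lemma \ref{comp} shows that, at every $z'$,
\begin{equation}\label{neg}
w_-+\ell\le Ce^{C(|X|+T)}\ell_*\le Ce^{C(|X|+T)}\sigma^2Y.
\end{equation}
Since $y=w+2w_-+\ell$, it follows from \eqref{mv} that $\PP y\le(1+C\sigma^{6/5})Y\le2Y$. Introduce the nonnegative functions
\[
D_1=h(y)+\sqrt{\ell y}-\kappa^{-1}\partial_ew,\qquad D_2=h(Y)+h'(Y)(y-Y)-h(y).
\]
Equality in \eqref{key} at $z$, together with \eqref{mv} and the bound on $\PP y$, gives
\begin{equation}\label{jensen}
\PP D_1+\PP D_2+\sqrt{\ell_*Y}\le\PP\sqrt{\ell y}+C\sigma^{6/5}Y.
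\end{equation}

\emph{Step 3: Exponential growth in the direction $e$.} By the Cauchy--Schwarz inequality and \eqref{neg}, the right side of \eqref{jensen} is at most $Ce^{CT}\sigma Y$. For $|X|\le T$ we have $ce^{-CT}\le y/Y\le Ce^{CT}$. Therefore
\[
\int_{|X|\le T}\frac{D_1}y\,dX\le Ce^{CT}\sigma\le1.
\]
On this ball, $y$ is small, and \eqref{neg} shows that $w>0$ and $\ell\le y/4$. Thus $h(y)\ge3y/4$ and
\[
e\cdot\nabla_X\log y\ge\frac12-\frac{D_1}y.
\]
Average this over unit balls and integrate in the direction $e$. Since $|\nabla_X\log y|\le C$, we obtain, for $b\le1/4$ and $T\ge2$,
\[
y(X+bTe)\ge ce^{bT/2}y(X)\qquad\text{for }|X|\le bT.
\]
Keeping in $\PP y$ only the unit ball around $X+bTe$, we get
\[
2Y\ge cT^{-d/2}e^{-Cb^2T}e^{bT/2}y(X).
\]
Fix $b$ so small that this implies
\begin{equation}\label{core}
y(X)\le Ce^{-bT/4}Y\qquad\text{for }|X|\le bT.
\end{equation}

\emph{Step 4: The contradiction.} Recall that $\ell\le\ell_*e^{\gamma(|X|+2T)}$. Use \eqref{core} for $|X|\le bT$, and the Cauchy--Schwarz inequality for $|X|>bT$. If $\gamma$ is small in terms of $b$, then
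\[
\PP\sqrt{\ell y}\le Ce^{(2\gamma-b/8)T}\sqrt{\ell_*Y}+\big(2Y\,\PP[\ell\mathbf 1_{\{|X|>bT\}}]\big)^{1/2}\le Ce^{-cT}\sqrt{\ell_*Y}.
\]
Fix $T_1$ so large that the last factor $Ce^{-cT}$ is at most $1/2$, that \eqref{core} gives $y\le Y/2$, and that $\{|X|\le bT\}$ has probability at least $1/2$. Where $y\le Y/2$, we have $D_2\ge cY^{3/2}$. Hence \eqref{jensen} yields
\[
c\,\sigma Y=c\big(Y^{3/2}+\sqrt{\ell_*Y}\big)\le C\sigma^{6/5}Y.
\]
This is false for $\sigma_0$ small. We now fix $\sigma_0$.

\medskip\noindent
$\bullet$ \emph{Case 2: $Y<\sigma_0^{-2}\ell_*$.} If the proposition were false, this case would occur along a sequence with $\gamma,\kappa\to0$. Apply Lemma \ref{blow}. Since $\gamma\to0$, the rescaled $\ell/\ell_*$ tends to $1$ locally uniformly. The limit therefore satisfies
\[
|\nabla\tilde w|\le\Gamma(|\tilde w|),\qquad\Gamma(\zeta)=1+\zeta+\sqrt{1+\zeta},
\]
with equality at the origin, in a direction again called $e$.

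If $\tilde w(0)>0$, then $\Gamma(\tilde w)-\partial_e\tilde w$ has a local minimum on $\{T\le0\}$ at the origin. But there
\[
\big(\partial_T-\dive\B\nabla\big)\big(\Gamma(\tilde w)-\partial_e\tilde w\big)=-\Gamma''(\tilde w)\,\B\nabla\tilde w\cdot\nabla\tilde w>0,
\]
which is impossible.

If $\tilde w(0)=0$, then $|\nabla\tilde w(0)|=2$. So $\tilde w_n(0,\cdot)$ has zeros $X_n\to0$ at which $|\nabla\tilde w_n|\to2$. At a zero, the definition of $\ell_1$ gives $|\nabla\tilde w_n|\le\ell/\ell_*\to1$. This contradiction completes the proof.
\end{proof}

From now on $\gamma$ is fixed. Let $M(t)$ be the maximum of $u$ on $[0,t]\times\R^d$, and put $t_*=\kappa^{-1}\log(1/G_0)$.

\begin{lemma}[Maximum principle]\label{max}
Let $\kappa$ be small and $\eta\le G_0$. If $t\le t_*$ or $\ell_0(t)\ge2\eta^{3/5}$, then
\[
M(t)\le M(0)+G_0^{3/4}.
\]
The corresponding lower bound holds for the minimum. For constant $E$ and $\eta=0$, both bounds hold for all $t$.
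\end{lemma}

\begin{proof}
For $t\le t_*$, \eqref{gr} gives $M(t)\le M(0)+C_\kappa G_0^{1-\kappa}$.

Now let $t\ge t_*$, and suppose that $u(t,x)=M(t)=:k$. Apply Proposition \ref{grad} on $[0,t]$. There $\nabla u=0$ wherever $u=k$, so $\ell=\ell_0$ and $y(t,x)=\ell_0(t)$. Take $\tau=\kappa^{-1/2}\log(1/\ell_0(t))$. Then $\tau\le t/3$, and Lemma \ref{comp} gives
\begin{equation}\label{record}
|u-k|+\G\le\ell_0(t)^{0.99}\quad\text{on }[t-3\tau,t]\times B_{2C_0\tau}(x),\qquad e^{-c\tau}\le\ell_0(t).
\end{equation}
By Lemma \ref{mean}, $k\le M(t-\tau)+\ell_0(t)^{3/2}$.

Hence $M$ increases by at most $\ell_0(t)^{3/2}$ on $[t,t+1]$, for every $t\ge t_*$. As long as $\ell_0\ge2\eta^{3/5}$, we have $\ell_0(t)\le2G_0^{3/4}e^{-\gamma\kappa^2t}$. These increments then add up to at most $C_\kappa G_0^{9/8}$. The minimum is treated in the same way.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S6}

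Fix $\kappa$ and $\delta$ small enough for Sections \ref{S4} and \ref{S5}, and for Proposition \ref{entropy} below. Let $\delta'$ be given by Lemma \ref{slow}, and put $\delta_0=\delta'/2$. In the proofs of the theorems, constants may also depend on the data.

\medskip\noindent
$\bullet$ \emph{Step 1: Reductions.} We move to the frame of velocity $\partial_uf(u_1,E)$. This velocity is bounded, so (H1)--(H3) and all the preceding estimates hold uniformly in it. By \eqref{osc}, we now have $|\partial_uf|\le\delta'$ on an interval $I'\subset I$ containing $[u_1,u_2]$ in its interior.

Let $\pi:\R^d\to\R^d$ be smooth, periodic and equal to the identity on $B_1$. For $R'\ge1$, the data $U_0(R'\pi(x/R'))$ are periodic, take values in the range of $U_0$, and are uniformly bounded in $C^s$. They agree with $U_0$ on $B_{R'}$. By finite propagation speed, it suffices to prove Theorems \ref{T1} and \ref{T2} for these data, with constants independent of $R'$.

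\medskip\noindent
$\bullet$ \emph{Step 2: The initial layer.} Here $\eta=0$, but for later use we allow $\eta\le\eps^{0.99}$. In the fast variables the data are $U_0(\eps x)$, so $G(0,\cdot)\le C\eps$. The equilibria are exponentially stable for $\dot v=q(u,v,E)$, and $\mathcal U$ is compact. So there is a time $T_0$ at which all trajectories issued from the values of $U_0$ satisfy $|r|\le c\delta$, with $c$ as small as we wish.

By the local energy estimate, the solution exists on $[0,T_0]$ for small $\eps$. There it satisfies $G\le C(\eps+\eta)$ and stays within $C(\eps+\eta)$ of these trajectories. Now apply Lemma \ref{growth} from time $T_0$, with $b$ small compared with the decay rate $c$ in that lemma. By continuity, the solution exists up to $t_\eps=T_0+c^{-1}\log(1/\eps)$, and
\begin{equation}\label{layer}
G\le\eps^{0.9},\quad|u-u_0(\eps\,\cdot)|\le\eps^{0.8}\quad\text{on }[0,t_\eps],\qquad\G(t_\eps,\cdot)\le\eps^{0.9}.
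\end{equation}

\noindent
$\bullet$ \emph{Step 3: Bootstrap.} Take $t_\eps$ as the new initial time, with $G_0=\eps^{0.9}$. As long as $u\in I'$ and $\G\le\delta$, Lemmas \ref{slow} and \ref{max} give
\[
\G\le\delta/2,\qquad u_1-\sqrt\eps\le u\le u_2+\sqrt\eps.
\]
For small $\eps$, these bounds improve both assumptions. The solution is therefore global, and \eqref{bounds} follows on returning to the original variables.\qed

\section{Proof of Theorem \ref{T2}}\label{S7}

\subsection{Entropy inequalities}

We return to the setting of Section \ref{S5}. Put
\[
t_0=\kappa^{-3},\qquad\K(z)=\kappa^{d+2}e^{-\gamma\|z\|},\qquad\M(z)=\sup_{z'}\G(z')e^{-\gamma\|z-z'\|/2}.
\]
For a small $\theta>0$, define
\[
\chi_k=\max\Big\{-1,\min\Big\{1,\frac w{\theta\ell}\Big\}\Big\},\qquad
m_k=\frac{|\nabla w|^2}{\theta\ell}\mathbf 1_{\{|w|<\theta\ell,\ t_0\le t\le t_1\}}.
\]
Double integrals are taken over $[t_0,t_1]\times\R^d$.

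\begin{proposition}\label{entropy}
There are $\theta$, $\kappa$ and $\delta$ such that, for every $k\in I'$ and every smooth $\varphi\ge0$ decaying rapidly in $x$,
\begin{equation}\label{ent}
\begin{aligned}
\int|w|\varphi\,dx\Big|_{t_0}^{t_1}+c\iint m_k\varphi
&\le\iint\Big(|w|\pt\varphi+\sgn(w)\big(f(u,E)-f(k,E)\big)\cdot\nabla\varphi\Big)\\
&\quad-\iint\chi_k\varphi\dive f(k,E)+C_\kappa\ell_0(0)\int\varphi(t_0)\,dx\\
&\quad+C_\kappa\iint\Big((\M+\ell_0)|\nabla_{t,x}\varphi|+\ell_0\mathbf 1_{\{|w|\le\ell_0\}}\varphi\Big).
\end{aligned}
\end{equation}
The same holds for periodic $\varphi$, with integrals over a period. Moreover,
\begin{equation}\label{M2}
\M^2\le C_{\kappa,I'}\Big(\ell_0+\int_{I'}\K*m_k\,dk\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Dissipation controls the envelope.} We show that, with $C$ independent of small $\theta$ and $\kappa$,
\begin{equation}\label{cover}
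\ell_1(z)\ge\ell_0(t)\quad\Longrightarrow\quad\kappa^2\ell(z)\le C\,\K*m_k(z).
\end{equation}
Let $z^*$ attain the supremum defining $\ell_1(z)$. The Lipschitz bounds on $\log\ell_1$ and $\log\ell_0$ give
\[
\ell_1(z^*)=\kappa^{-1}|\nabla u(z^*)|=e^{\gamma\|z-z^*\|}\ell_1(z)\ge\ell_0(t^*).
\]
Thus $w(z^*)=0$ and $|\nabla w(z^*)|\ge\kappa\ell(z^*)/2$. By \eqref{late}, $t^*\ge2t_0$.

Let $\hat w$ be the rescaling of $w$ at $z^*$, as in Lemma \ref{blow}. By that lemma, for small $\kappa$, both $\hat w$ and $\nabla\hat w$ are uniformly close near the origin to a solution of a heat equation and its gradient. The derivatives of this solution are bounded by fixed constants. So there are a direction $e$ and a fixed small $b>0$ with
\[
\partial_e\hat w\ge\tfrac14\quad\text{for }|X|,|T|\le2b,\qquad|\hat w|\le\tfrac b8\quad\text{for }|X|,|T|\le cb,
\]
where $T\le0$. On these sets $\ell/\ell(z^*)\in[1/2,2]$.

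Take $\theta\le b/8$. For $|X|,|T|\le cb$, the function $\hat w$ runs through $[-\theta/2,\theta/2]$ on the segment from $X-be$ to $X+be$. The integral of $m_k$ along this segment is therefore at least $\kappa^2\ell(z^*)/8$. Integrating in the other variables gives
\[
\K*m_k(z)\ge c\kappa^2e^{-\gamma\|z-z^*\|}\ell(z^*)\ge c\kappa^2\ell_1(z),
\]
which proves \eqref{cover}.

\smallskip
\emph{Step 2: A regularized entropy.} Put $\mathcal H=w^2/(2\theta\ell)+\theta\ell/2$ on $\Omega=\{|w|<\theta\ell\}$, and $\mathcal H=|w|$ elsewhere. By \eqref{cons},
\[
\pt\mathcal H+\dive(\chi_kJ)+\chi_k\dive f(k,E)=\mathbf 1_\Omega\Big(\partial_\ell\mathcal H\,\pt\ell+J\cdot\frac{\nabla w-w\nabla\log\ell}{\theta\ell}\Big).
\]
On $\Omega$ we have $|\partial_\ell\mathcal H\,\pt\ell|\le\theta\kappa^2\ell$ and $|w\nabla\log\ell|\le\theta\kappa\ell$. If $\kappa$ is small in terms of $\theta$, Lemma \ref{blow} shows that
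\[
|J+\B(k,E)\nabla w|\le\theta\kappa\ell\qquad\text{on }\Omega\cap\{t\ge t_0\}.
\]
By ellipticity and \eqref{cover}, for $t\ge t_0$ the right side of the identity is at most
\[
-c_2m_k+C\theta\kappa^2\ell\mathbf 1_\Omega\le-c_2m_k+C_2\theta\,\K*m_k+C\ell_0\mathbf 1_{\{|w|\le\ell_0\}}.
\]
The constants $c_2$, $C_2$ and $\|\K\|_{L^1}$ do not depend on $\theta$ or $\kappa$. Fix $\theta$ with $C_2\theta\|\K\|_{L^1}\le c_2/2$, and then fix $\kappa$ and $\delta$.

\smallskip
\emph{Step 3: Integration.} By \eqref{key}, $m_k\le C_\kappa\G$. Write the increments of $\varphi$ as integrals of its gradient along segments. The definition of $\M$ then gives
\[
\iint\varphi\,\K*m_k\le\|\K\|_{L^1}\iint m_k\varphi+C_\kappa\iint\M|\nabla_{t,x}\varphi|.
\]
We also have $\ell\le C_\kappa(\M+\ell_0)$ and
\[
0\le\mathcal H-|w|\le\ell,\qquad\big|\chi_kJ-\sgn(w)\big(f(u,E)-f(k,E)\big)\big|\le C(\G+\ell).
\]
Finally $\ell(t_0,\cdot)\le C_\kappa\ell_0(0)$, by \eqref{gr}. Multiplying the inequality of Step 2 by $\varphi$ and integrating yields \eqref{ent}.

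To prove \eqref{M2}, write $\ell^k$ for the envelope at level $k$. By Lemma \ref{comp}, $\ell^k\ge c\G$ whenever $|u-k|\le c\G$. Hence $\G^2\le C_{I'}\int_{I'}\ell^kdk$. The logarithm of this integral is $\gamma$-Lipschitz for $\|\cdot\|$, so $\M^2$ obeys the same bound. Now use \eqref{cover}.
\end{proof}

\subsection{Error estimates}

Apply Proposition \ref{entropy} to the solution of Section \ref{S6}, with $\eta=0$, and return to the original variables. In \eqref{ent}, the terms $m_k$ and $\ell_0\mathbf 1_{\{|w|\le\ell_0\}}$ acquire a factor $1/\eps$. The initial time $t_0$ becomes $O(\eps\log(1/\eps))$. Until then $|u^\eps-u_0|\le C\eps^{0.8}$, by \eqref{layer} and \eqref{gr}. Also $\ell_0\le\sqrt\eps$ and $\int\ell_0\,dt\le C\eps^{3/2}$.

Let $t_0\le t_1\le T$, and put $\psi=e^{-t-\langle x-x_0\rangle}$. Since $|\partial_uf|\le1$ on $I'$, we have $\pt\psi+\sup_{I'}|\partial_uf|\,|\nabla\psi|\le0$. The choice $\varphi=\psi$ gives $\iint m_k\psi\le C\eps$. The kernel $\K$ now has width $O(\eps)$, so \eqref{M2} gives
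\begin{equation}\label{diss}
\iint\M^2\psi\le C\eps.
\end{equation}
As $|r|\le\M$, and $|r|\le Ce^{-ct/\eps}+C\eps^{0.9}$ before time $t_0$, this proves the estimate for $v^\eps$.

For $u^\eps$ we use Kuznetsov's argument \cite{Ku}. Let $\omega_\varrho$ be a mollifier supported in $(0,\varrho)\times B_\varrho$, and put $\varphi=\psi(z)\omega_\varrho(z'-z)$. Apply \eqref{ent} with $k=u^*(z')$ and integrate in $z'$. Add the entropy inequality for $u^*$ in the variable $z'$, with $k=u^\eps(z)$, integrated in $z$. The terms with derivatives of $\omega_\varrho$ cancel, apart from the error term in \eqref{ent}. Those with derivatives of $\psi$ have the favourable sign. By \eqref{diss} and the translation estimate for $u^*$,
\[
\int|u^\eps-u^*|\psi\,dx\Big|_{t=t_1}\le C_T\Big(\varrho+\frac{\sqrt\eps}\varrho\Big).
\]
Take $\varrho=\eps^{1/4}$. For $t\le t_0$, the estimate follows by comparing both functions with $u_0$.\qed

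\section{Proof of Theorem \ref{T3}}\label{S8}

\noindent
$\bullet$ \emph{Step 1: The hypotheses.} Here $u=\rho$, $V=\mu(\rho)E$ and $f=g(\rho)E$. Take $I=I'=[\rho_1/2,2\rho_2]$. Let $\mathcal E$ be a closed ball around $0$, so small that
\begin{equation}\label{sub}
k|V_\rho(k,E)|<\sqrt{p'(k)}\qquad\text{on }I\times\mathcal E.
\end{equation}
Hypothesis (H1) holds with $S=\operatorname{diag}(p'(\rho)/\rho^2,\mathrm{Id})$. In the frame moving with $V$, the eigenvalues of $L(\xi)$ are $-1/\mu$ (if $d\ge2$) and the roots of
\[
\lambda^2+\lambda/\mu+p'|\xi|^2+ikV_\rho\cdot\xi/\mu=0.
\]
For $a_1>0$, the roots of $\lambda^2+a_1\lambda+a_2+ia_3$ have negative real parts exactly when $a_3^2<a_1^2a_2$. By \eqref{sub}, this condition still holds after a shift of $\lambda$ by $c\min\{1,|\xi|^2\}$. This proves (H2).

The eigenvectors in (H3) are $(0,W_v)$ with $W_v\perp\xi$, and the multiples of $(k,\pm\sqrt{p'}\,\xi/|\xi|)$. The quadratic form is $\mu^{-1}(V_\rho W_u-W_v)\cdot W_v$. It is negative on each of them, by \eqref{sub}.

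While $\rho\in I$, we have $|E|\le C\beta_0$. For $\beta_0$ small, $E\in\mathcal E$ and the drift is at most $\delta'$. In the fast variables,
\[
\dive E=\beta\eps(\rho-1),
\]
and $\nabla E$, $\pt E$ are $\beta\eps$ times double Riesz transforms of $\rho$ and $\rho v$. These operators are bounded on $L^2$ and have kernels $O(|x|^{-d})$. On a torus of size $1/\eps$, they thus have norm $O(\log(1/\eps))$ for $[\,\cdot\,]_{s-1}$. So the condition on $E$ in \eqref{A} holds with $\eta=(\beta\eps)^{0.99}$, for small $\eps$, as long as $U$ and $G$ are bounded.

\medskip\noindent
$\bullet$ \emph{Step 2: Upper and lower bounds for $\rho$.} Steps 2 and 3 of Section \ref{S6} now apply, except at times $t>t_*$ with $\ell_0(t)<2\eta^{3/5}$. We show that at such a time one cannot have $\rho(t,x)=M(t)=k\ge\rho_2$.

Suppose otherwise, and take $\tau$ as in \eqref{record}. Freeze $\bar E=E(t,x)$, and evaluate $\mu$, $p'$, $V$, $V_\rho$ at $(k,\bar E)$. With $\mathrm D=\pt+V\cdot\nabla$,
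\[
(\pt-\LL)W=\Big(\mathrm DW_u+k\dive W_v,\ \ \mathrm DW_v+\frac{p'}k\nabla W_u+\frac{W_v-V_\rho W_u}\mu\Big).
\]
Put $W=(\rho-k,v-V)$. Since $\ell_0(t)^{1.98}\le C(\beta\eps)^{1.1}$, \eqref{record} gives
\begin{equation}\label{forced}
(\pt-\LL)W=(0,E-\bar E)+O\big((\beta\eps)^{1.1}\big)
\end{equation}
in the norm $[\,\cdot\,]_{s-1}$ on $\mathcal C_\tau(z)$. Let $\vartheta=\beta\eps\,k\mu\,(k-1)$, and define $W^1$ at $(t',x')$ by
\[
W^1_u=\vartheta(t-t'),\qquad
W^1_v=V_\rho(W^1_u+\mu\vartheta)+\int_0^{t'-t+3\tau}e^{-\zeta/\mu}(E-\bar E)(t'-\zeta,x'-\zeta V)\,d\zeta.
\]
Then $W^1$ solves the second component of \eqref{forced} with no error. By \eqref{record} and the formula for $\dive E$,
\[
k\dive W^1_v=\vartheta+O\big(\beta\eps\,\ell_0(t)^{0.99}\big).
\]
So $W^1$ satisfies \eqref{forced} too, and $[W^1]_{s-1}\le C\tau\eta$. Apply Lemma \ref{kernel}(iii) to $W-W^1$. Since $W_u\le0$ and $\tau\le C\log(1/(\beta\eps))$,
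\[
0=(W_u-W^1_u)(t,x)\le-\vartheta\tau+C\tau^{d+1}(\beta\eps)^{1.1}.
\]
As $\vartheta\ge c\beta\eps$, this is false for small $\eps$, uniformly in $\beta$. A running minimum $k\le\rho_1$ is excluded in the same way, because then $\vartheta\le-c\beta\eps$. The bootstrap therefore closes, and gives the global solution with the stated bounds.

\medskip\noindent
$\bullet$ \emph{Step 3: A measure-valued limit.} Fix $(E_0,\beta)$ and a finite time interval, and return to the original variables. The fields $E^\eps$ are bounded in $W^{1,p_0}_{t,x}$ for every finite $p_0$. Along a subsequence, $E^\eps\to E$ uniformly, and $\rho^\eps$ generates a Young measure $\mathsf n_{t,x}$ supported in $[\rho_1,\rho_2]$. The limit satisfies $\nabla E\in L^2$ and $\dive E\in L^\infty$.

Now $\ell_0\le C\eps^{0.59}$, so
\[
\frac1\eps\int\ell_0\mathbf 1_{\{|\rho^\eps-k|\le\ell_0\}}\,dk\le\frac{2\ell_0^2}\eps\longrightarrow0.
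\]
Also $\dive f(k,E^\eps)=\beta g(k)(\rho^\eps-1)$ is bounded. Take $\varphi=1$ in \eqref{ent} and integrate in $k$. With \eqref{M2}, this gives $\M\to0$ in $L^2$. In particular $v^\eps-\mu(\rho^\eps)E^\eps\to0$, and
\[
\int_I|\chi_k-\sgn(\rho^\eps-k)|\,dk\le C(\M+\ell_0)\longrightarrow0\quad\text{in }L^2.
\]
Average \eqref{ent} in $k$ against an even mollifier, let $\eps\to0$, and then remove the mollifier. We obtain \eqref{entEP}, averaged in $\rho$ against $\mathsf n_{t,x}$, for every $k$ in the interior of $I$, with $\sgn0=0$. The initial value is $|\rho_0-k|$. Since $\rho_0$ is continuous, a partition of unity shows that $\int\langle\mathsf n_{t,x},|\rho-\rho_0(x)|\rangle dx$ has essential limit $0$ as $t\to0$.

\medskip\noindent
$\bullet$ \emph{Step 4: Strong convergence.} We combine DiPerna's doubling argument \cite{DiP} with the commutator computation of \cite{DL}; see \cite{PD} for a related rigidity argument. Put
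\[
\mathsf q(\rho,k)=\sgn(\rho-k)(g(\rho)-g(k)),\qquad
\Xi(t)=\int\langle\mathsf n_{t,x}\otimes\mathsf n_{t,x},|\rho-k|\rangle\,dx.
\]
Integrate the inequality of Step 3 in $k$ against $\mathsf n_{t',x'}$, and add the symmetric inequality. Test with a function of time, multiplied by mollifiers in $t-t'$ and in $x-x'$. Remove the time mollifier first. The flux terms add up to
\[
\iint\langle\mathsf n_{t,x}\otimes\mathsf n_{t,x'},\mathsf q\rangle\,\big(E(t,x)-E(t,x')\big)\cdot\nabla\omega_\varrho(x-x')\,dx\,dx'.
\]
Write $x'=x-\varrho\zeta$ and let $\varrho\to0$. The difference quotients of $E$ converge in $L^2$. The bracket converges in $L^2$ to its value on the diagonal, as one sees by approximating $\mathsf q$ by sums of products. So the expression tends, in $L^1$ in time, to
\[
-\int\langle\mathsf n_{t,x}\otimes\mathsf n_{t,x},\mathsf q\rangle\dive E\,dx=O(\Xi).
\]
The two source terms combine into
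\[
\beta\sgn(\rho-k)\big[g(k)(\rho-1)-g(\rho)(k-1)\big],
\]
which is continuous and $O(|\rho-k|)$. Hence $\Xi'\le C\Xi$ in distributions. Since $\Xi(0+)=0$, we get $\Xi=0$.

Thus $\mathsf n_{t,x}$ is a Dirac mass, and $\rho^\eps$ converges strongly. The limit satisfies the Poisson equation, and \eqref{entEP} for $k$ in the interior of $I$. Levels below $\rho_1$ and above $\rho_2$ give the weak form of \eqref{drift}, and therefore \eqref{entEP} for all remaining $k$.\qed

\end{document}
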